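# A Gindikin-type theorem for all hyperbolic polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be a hyperbolic polynomial in $n\ge2$ variables. We prove that $p^{-\alpha}$ is the Laplace transform of a positive measure for every real $\alpha\ge n-2$. The best previous bound was $4096n^2$, and the Lorentz form shows that no bound below $(n-2)/2$ is possible. For $n=4$ we obtain the sharp range $\alpha\ge1$. Thus every homogeneous hyperbolic operator with constant coefficients in three space dimensions has a nonnegative fundamental solution. For $\alpha>n-2+k$, the $k$-th differential of the Riesz kernel is itself hyperbolic. These results give Wishart laws with continuous shape parameters for arbitrary positive quadratic maps, without any homogeneity assumption.

## 1. Introduction

A real homogeneous polynomial $p$ on $\mathbb R^n$, of degree $d\ge1$, is *hyperbolic* with respect to $e$ if $p(e)>0$ and $t\mapsto p(x+te)$ has only real zeros for every real $x$. Its *hyperbolicity cone* $\Omega=\Omega_p$ is the component of $\{p>0\}$ containing $e$. We write $\Omega^*$ for the closed dual cone.

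A smooth function $G$ on $\Omega$ is *completely monotone* if $(-1)^j\partial_{v_1}\cdots\partial_{v_j}G\ge0$ for all $j\ge0$ and $v_1,\dots,v_j\in\Omega$. By the Bernstein–Hausdorff–Widder–Choquet theorem [SS, Theorem 2.2], this holds exactly when
$$G(x)=\int_{\Omega^*}e^{-\langle x,y\rangle}\,\mathcal R(dy)\qquad(x\in\Omega)$$
for a positive measure $\mathcal R$, the *Riesz measure* of $G$. The exponential family generated by $\mathcal R$ is the corresponding family of Wishart laws. The basic existence problem is to decide when $p^{-\alpha}$, or a product of such powers, is completely monotone.

### Previous results

For generalized power functions on homogeneous cones, the problem was solved by Gindikin [Gi] and Ishi [I]. Graczyk and Ishi [GI] defined Riesz measures and Wishart laws for "virtual" quadratic maps into arbitrary regular cones. They settled existence in the homogeneous case. In their general results, existence is a hypothesis.

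For the Lorentz form $x_1^2-x_2^2-\dots-x_n^2$, the admissible exponents are exactly $\alpha=0$ and $\alpha\ge(n-2)/2$ [SS, Theorem 1.9].

Scott and Sokal [SS] asked whether every hyperbolic polynomial has a completely monotone negative power. Michałek, Sturmfels, Uhler and Zwiernik [MSUZ, Conjecture 3.5] conjectured that all large exponents work. This was proved for elementary symmetric polynomials in [KMS], and in general by Wei [W].

Wei proves positivity and log-concavity for $\alpha\ge4096n^2$ by comparing the Riesz kernel with a Gaussian approximation. He also shows that the $n^2/\alpha$ error in that comparison is attained by the Lorentz form. A linear bound therefore calls for a different method.

### New results

Throughout, $n\ge2$. Let $p,p_1,\dots,p_r$ be hyperbolic with respect to $e$, with $\Omega_{p_j}\supseteq\Omega=\Omega_p$. We allow $r=0$. Put
$$G=p^{-\alpha}p_1^{-\beta_1}\cdots p_r^{-\beta_r},\qquad \beta_j\ge0,\qquad D=\alpha d+\sum_j\beta_j\deg p_j. \tag{1.1}$$

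**Theorem A.** *If $\alpha\ge n-2$, then $G$ is completely monotone on $\Omega$. In particular, $p^{-\alpha}$ is completely monotone for every $\alpha\ge n-2$.*

The factors $p_j^{-\beta_j}$ need not be completely monotone themselves.

**Theorem B.** *If $n=4$, then $p^{-\alpha}$ is completely monotone for every $\alpha\ge1$. In particular, the fundamental solution of $p(\partial)$ supported in $\Omega^*$ is a positive measure.*

The Lorentz form shows that the bound $1$ cannot be lowered, and that the last assertion fails for every $n\ge5$. For $n=3$, positivity of the fundamental solution follows from the Helton–Vinnikov determinantal representation [HV]. Such representations do not exist in general for $n=4$.

**Theorem C.** *Suppose that $\overline\Omega$ contains no line. Let $k\ge1$ be an integer and let $\alpha>n-2+k$. Then the Riesz measure of $G$ has a density $R$ that is positive and $C^k$ on $\operatorname{int}\Omega^*$. For every $y\in\operatorname{int}\Omega^*$, the form*
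$$u\longmapsto\partial_u^kR(y)$$
*is hyperbolic with respect to $y$, and its hyperbolicity cone contains $\operatorname{int}\Omega^*$. In particular, if $\alpha>n$, then $R^{1/(D-n)}$ is concave, so $R$ is log-concave.*

Let $\alpha_*(n)$ be the least number such that $p^{-\alpha}$ is completely monotone for all hyperbolic $p$ in $n$ variables and all $\alpha\ge\alpha_*(n)$. We obtain
$$\frac{n-2}{2}\le\alpha_*(n)\le n-2,\qquad\alpha_*(4)=1.$$
We expect the lower bound to be the true value for every $n$, but we do not prove this.

Here is the consequence in the setting of [GI]. Let $\mathcal C\subset\mathbb R^n$ be a regular open convex cone. A quadratic map $q:\mathbb R^M\to\mathbb R^n$ is $\mathcal C$-positive if $q(x)\in\overline{\mathcal C}\setminus\{0\}$ for $x\ne0$. Define the symmetric matrix $\phi_q(\eta)$ by $x^{\mathsf T}\phi_q(\eta)x=\langle q(x),\eta\rangle$. A Riesz measure for the virtual map $\bigoplus q_j^{\oplus s_j}$ is a positive measure whose Laplace transform is $\prod_j(\det\phi_{q_j})^{-s_j/2}$, up to a normalizing constant.

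**Corollary.** *For every $\mathcal C$-positive $q$, the Riesz measure and Wishart laws of $q^{\oplus s}$ exist for all real $s\ge2n-4$, independently of $M$. For $n=4$ they exist for all $s\ge2$. If $\{\phi_q\succ0\}=\operatorname{int}\mathcal C^*$, they also exist for*
$$q^{\oplus s}\oplus q_1^{\oplus s_1}\oplus\dots\oplus q_r^{\oplus s_r}$$
*whenever $s\ge2n-4$, all $s_j\ge0$, and the $q_j$ are $\mathcal C$-positive.*

Indeed, $\det\phi_q$ is hyperbolic with cone $\{\phi_q\succ0\}\supseteq\operatorname{int}\mathcal C^*$, so Theorems A and B apply.

### Method

The Riesz kernel is an oscillatory integral. We prove that weighted versions of this integral over half-spaces never vanish, by induction on the dimension. The induction alternates two steps.

1. If the phases of the integrals on all hyperplanes are monotone, a winding number computation gives nonvanishing in the next dimension.
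2. Nonvanishing, together with Rolle's theorem, gives monotonicity of the phase in that dimension.

Theorem B uses a separate argument, in which an elliptic equation on the sphere selects the contour of integration.

## 2. Preliminaries

We use two classical facts.

* **Gårding [Gå].** The cone $\Omega_p$ is convex, and $p$ is hyperbolic with respect to each of its points. In particular, $p$ has no zeros in $\Omega_p+i\mathbb R^n$.
* **Nuij [N].** Every polynomial hyperbolic with respect to $e$ is a limit of strictly hyperbolic polynomials of the same degree. Here *strictly* means that $t\mapsto p(x+te)$ has simple zeros whenever $x\notin\mathbb Re$.

On tube domains, powers are taken with the branch that is positive at real points. For $z\in\mathbb C^m$ we write $z^2=\sum z_j^2$.

A *real zero pair* $(f,K)$ consists of a nonempty open convex set $K\subset\mathbb R^m$ and a real polynomial $f$ that is positive on $K$, vanishes on $\partial K$, and has only real zeros on every line meeting $K$. Restricting $(p,\Omega_p)$ to an affine subspace meeting $\Omega_p$ gives such a pair.

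For $x\in K$ and real $\xi$, write $f(x+z\xi)=f(x)\prod_j(1+\lambda_jz)$ with $\lambda_j\in\mathbb R$. Then
$$\frac{|f(x+i\xi)|^2}{f(x)^2}=\prod_j(1+\lambda_j^2)\ge1+\sum_j\lambda_j^2=1-\partial_\xi^2\log f(x). \tag{2.1}$$
This bound is also used in [W]. The quadratic form $-\partial_\xi^2\log f(x)$ is positive definite when $K$ contains no line.

Call the pair *smooth* if $K$ is bounded and $\nabla f\ne0$ on $\partial K$. Then $K$ coincides with $\{f>0\}$ near each $x^*\in\partial K$, and $\langle\nabla f(x^*),x-x^*\rangle>0$ for $x\in K$. Smoothness is therefore preserved by restriction to affine subspaces meeting $K$.

**Lemma 2.1.** *For a smooth pair, the Hessian of $f$ at $x^*\in\partial K$ is negative definite on the tangent hyperplane.*

*Proof.* Let $v\ne0$ be tangent. The polynomial $f(x^*+tv)$ is not identically zero. Otherwise $\partial K$ would meet this line in a nonempty open and closed subset, contrary to boundedness. So $f(x^*+tv)=ct^j+O(t^{j+1})$, with $c\ne0$ and $j\ge2$.

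Put $\nu=\nabla f(x^*)$. As $\delta\downarrow0$, the real-rooted polynomials $\delta^{-1}f(x^*+\delta\nu+\delta^{1/j}tv)$ converge to $|\nu|^2+ct^j$. By Hurwitz's theorem the limit is real-rooted. Hence $j=2$ and $c<0$. ∎

## 3. Nonvanishing in one variable

**Lemma 3.1.** *Consider a finite product and a finite nonempty sum*
$$g_0(z)=\prod_j(1+\lambda_jz)^{-a_j},\qquad\psi(z)=\sum_\nu\frac{c_\nu}{1+\kappa_\nu z}.$$
*Assume that $a_j,c_\nu>0$, that the $\kappa_\nu$ are real, and that the $\lambda_j$ are nonzero real numbers among which both signs occur. Then, for every integer $l$ with $1\le l<\sum a_j$,*
$$\int_0^\infty t^{l-1}g_0(it)\psi(it)\,dt\ne0.$$

*Proof.* Let $\mathbb H$ be the open upper half-plane and let $\kappa=\max\kappa_\nu$. Put
$$w(z)=\frac{z^{l-1}g_0(z)}{1+\kappa z},\qquad\theta(z)=\sum_\nu c_\nu\frac{1+\kappa z}{1+\kappa_\nu z}.$$
Either $\theta$ is a positive constant, or $\operatorname{Im}\theta>0$ on $\mathbb H$.

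Give $\overline{\mathbb H}\cup\{\infty\}$ the length metric $|w(z)||dz|$. A local primitive of $w$ shows that this metric is flat, with straight boundary at regular real points. The remaining points are as follows.

* At a real singular point $x\ne0$, we have $|w|\asymp|z-x|^{-a}$ with $a>0$. If $a\ge1$, the point is at infinite distance, and we delete it.
* If $a<1$, a primitive is a constant times $\zeta^{1-a}$ in a real local coordinate $\zeta$. So the point is a corner of angle $\pi(1-a)<\pi$.
* The points $0$ and $\infty$ are vertices of finite angle at finite distance, because $1\le l<\sum a_j$.

The resulting length space is complete and locally compact. Hence there is a shortest path $\gamma$ from $0$ to $\infty$ [BBI, §2.5]. It cannot pass through a corner of angle less than $\pi$. Thus it is locally straight, which means that $w\,dz=e^{i\varphi}ds$ along $\gamma$, where $\varphi$ is constant and $s$ is arclength.

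If an interior point of $\gamma$ were real, straightness would force $\gamma$ to follow the boundary in both directions. It would then be a real half-axis. This is impossible, since each half-axis contains a corner or a deleted point. So the interior of $\gamma$ lies in $\mathbb H$.

A primitive of $w\theta=z^{l-1}g_0\psi$ on $\mathbb H$ extends continuously to $0$ and $\infty$. Therefore
$$\int_0^{i\infty}w\theta\,dz=e^{i\varphi}\int_\gamma\theta\,ds\ne0.\qquad∎$$

## 4. Induction on the dimension

Let $L\ge m\ge1$ be integers. Call a function $g=f^{-\beta}h$ on $K+i\mathbb R^m$ *$L$-admissible* if the following conditions hold.

**(a)** $(f,K)$ is a smooth real zero pair and $\beta>L$.

**(b)** For some open convex $K'\supset\overline K$, the function $h$ is bounded and holomorphic on $K'+i\mathbb R^m$, and positive on $K'$.

**(c)** For every $x\in K$ and real $\omega\ne0$, the function $z\mapsto g(x+z\omega)$ has the form $g_0\psi$ of Lemma 3.1, with $\sum a_j>L$.

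Admissibility is preserved by real affine changes of coordinates and by restriction to affine subspaces of positive dimension meeting $K$. It is also preserved by multiplication by $(1-z^2/\varrho^2)^{-\tau}$, where $\tau\ge0$ and $\overline K\subset\{|x|<\varrho\}$.

By (2.1) and Cauchy's estimates, $g(x+i\xi)$ and its derivatives are $O((1+|\xi|)^{-\beta})$, locally uniformly in $x\in K$. This justifies the differentiations and contour shifts below.

Let $(a,b)$ be the range of $x_1$ on $K$. For $\mu\in(a,b)$, choose $x\in K$ with $x_1=\mu$. For $1\le l\le L-m+1$, define
$$F_0(\mu)=\int_{\mathbb R^{m-1}}g\big(x+i(0,\xi')\big)\,d\xi',\qquad F_l(\mu)=\frac{(-i)^l}{(l-1)!}\int_{\xi_1>0}\xi_1^{l-1}g(x+i\xi)\,d\xi.$$
When $m=1$, we take $F_0=g$. Since $\partial_{x_j}g=-i\partial_{\xi_j}g$, these integrals do not depend on the choice of $x$, and
$$F_l'=F_{l-1}.$$

The symmetry $g(\bar z)=\overline{g(z)}$ shows that $F_0$ is real. It also gives, for any fixed $x^0\in K$,
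$$P_l(\mu):=-2\operatorname{Im}F_l(\mu)=\frac1{(l-1)!}\int_{\mathbb R^m}(\mu-x_1^0-i\xi_1)^{l-1}g(x^0+i\xi)\,d\xi. \tag{4.1}$$
Thus $P_1=\int g(x^0+i\xi)\,d\xi$ is a constant, and $P_l$ is a real polynomial whose coefficient of $\mu^{l-1}$ is $P_1/(l-1)!$.

**Proposition 4.1.** *Let $g$ be $L$-admissible in dimension $m$, and let $1\le l\le L-m+1$. Then:*

1. *$P_1>0$, and $P_l$ has $l-1$ simple zeros in $(a,b)$.*
2. *$\operatorname{Im}(F_{l-1}\overline{F_l})>0$ on $(a,b)$. Thus $F_l$ has no zeros and its argument is strictly increasing. The total increase is $l\pi$.*

We prove this by induction on $m$, for all $L$ simultaneously. When $m\ge2$, assume the proposition in all smaller dimensions.

### Step 0. Scaling at the boundary

By Lemma 2.1, at each $x^*\in\partial K$ there are affine coordinates $(z_{\rm n},z_{\rm t})\in\mathbb R\times\mathbb R^{m-1}$, centred at $x^*$, in which
$$f=c(-z_{\rm n}-z_{\rm t}^2)+O(|z_{\rm n}||z|+|z|^3),\qquad c>0.$$
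In these coordinates put
$$g^\delta(z)=\frac{g\big(\delta(z_{\rm n}-1),\sqrt\delta\,z_{\rm t}\big)}{g(-\delta,0)}.$$
The corresponding rescalings of $f$ converge coefficientwise to $1-z_{\rm n}-z_{\rm t}^2$. The Hessian of minus the logarithm of this polynomial is positive definite at $0$. So (2.1) and (b) give, as $\delta\downarrow0$,
$$g^\delta(i\xi)\to(1-i\xi_{\rm n}+|\xi_{\rm t}|^2)^{-\beta}\ \text{ locally uniformly},\qquad|g^\delta(i\xi)|\le C(1+|\xi|)^{-\beta}. \tag{4.2}$$

### Step 1. The function $F_l$ has no zeros

For $m=1$ this is Lemma 3.1. Let $m\ge2$, and suppose, after a translation, that $F_l(0)=0$.

Let $(s_-,s_+)$ be the range of $x_2$ on $K\cap\{x_1=0\}$. For $s$ in this interval, choose $x(s)\in K$ whose first two coordinates are $(0,s)$. For $0\le\vartheta\le\pi$ and $j\in\{l,l+1\}$, put
$$M_j(s,\vartheta)=\int_0^\infty\!\!\int_{\mathbb R^{m-2}}t^{j-1}g\big(x(s)+i(t\sin\vartheta,-t\cos\vartheta,\xi'')\big)\,d\xi''\,dt.$$
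This equals $(j-1)!\,i^j$ times the value at $0$ of the function $F_j$ belonging to the restriction of $g$ to the hyperplane
$$(t,x'')\longmapsto x(s)+(t\sin\vartheta,-t\cos\vartheta,x'').$$
Since $l+1\le L-(m-1)+1$, the induction hypothesis gives
$$\operatorname{Re}(M_l\overline{M_{l+1}})>0. \tag{4.3}$$

For $0<\vartheta<\pi$, put $u=-\cot\vartheta$ and consider the integral over a wedge,
$$\Phi(s,\vartheta)=\int_{\xi_1>0,\ \xi_2<u\xi_1}\xi_1^{l-1}g(x(s)+i\xi)\,d\xi=\int_0^\vartheta\sin^{l-1}\!\varphi\;M_{l+1}(s,\varphi)\,d\varphi.$$
Using $\partial_{x_2}g=-i\partial_{\xi_2}g$ in the first expression, we get
$$\Phi_s=-i\sin^l\!\vartheta\;M_l,\qquad\Phi_\vartheta=\sin^{l-1}\!\vartheta\;M_{l+1}.$$
By (4.3), the Jacobian $\operatorname{Im}(\overline{\Phi_s}\Phi_\vartheta)$ is positive.

Our assumption $F_l(0)=0$ says that $\Phi(s,\pi)=0$ for every $s$. Hence $\Psi=\Phi/\sin^l\vartheta$ extends continuously to $0\le\vartheta\le\pi$, with nonzero boundary values
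$$\Psi(s,0)=M_{l+1}(s,0)/l,\qquad\Psi(s,\pi)=-M_{l+1}(s,\pi)/l.$$
Every zero of $\Psi$ has local degree $+1$. We compute the change of $\arg\Psi$ counterclockwise around the rectangle
$$[s_-+\delta,s_+-\delta]\times[0,\pi].$$

*The horizontal sides.* Apply the induction hypothesis on the hyperplane $\{x_1=0\}$, with $x_2$ as first coordinate. It shows that $\arg M_{l+1}(s,\pi)$ increases by $(l+1)\pi$ over $(s_-,s_+)$. Also $M_{l+1}(s,0)=\overline{M_{l+1}(s,\pi)}$. With the counterclockwise orientation, each horizontal side therefore contributes $-(l+1)\pi+o(1)$ as $\delta\downarrow0$.

*The right side.* Let $x^*$ maximize $x_2$ on $\overline K\cap\{x_1=0\}$. Since $\{x_1=0\}$ meets $K$, the tangent hyperplane at $x^*$ has the form $x_2=s_++u_0x_1$. In Step 0 take $z_{\rm n}=z_2-s_+-u_0z_1$. By completing squares, we may take the first component of $z_{\rm t}$ to be a positive multiple of $z_1$. List that component first and $z_{\rm n}$ second.

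This change of coordinates and the rescaling preserve the family of wedges. They change $u$ by an increasing affine map. So, up to a positive factor and an increasing reparametrization, $\Phi(s_+-\delta,\cdot)$ is the wedge integral $\Phi^\delta$ of $g^\delta$ based at $0$.

By (4.2), the corresponding functions $M_{l+1}^\delta$ converge uniformly on $[0,\pi]$. Since $\Phi^\delta(0)=\Phi^\delta(\pi)=0$, integration from the nearer endpoint shows that
$$\Phi^\delta/\sin^l\vartheta\longrightarrow\Phi^0/\sin^l\vartheta\quad\text{uniformly on }[0,\pi], \tag{4.4}$$
where $\Phi^0$ is the wedge integral of $(1-i\xi_2+\xi_1^2+|\xi''|^2)^{-\beta}$.

Integrating this function in $\xi''$ gives $C(1-i\xi_2+\xi_1^2)^{-\gamma}$, where $C>0$ and
$$\gamma=\beta-\frac{m-2}{2}>l+1.$$
The limit in (4.4) is nonzero at both endpoints, because
$$\int_0^\infty t^l(1\pm it)^{-\gamma}dt=(\pm i)^{-l-1}B(l+1,\gamma-l-1)\ne0.$$
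For $0<\vartheta<\pi$, integration in $\xi_2$ gives
$$\Phi^0(\vartheta)=\frac{-iC}{\gamma-1}\int_0^\infty t^{l-1}(1+t^2-iut)^{1-\gamma}\,dt.$$
Now $1+t^2-iut=(1+u^2/4)-(u/2+it)^2$. After rescaling $t$, the last integral becomes a positive multiple of
$$\int_0^\infty t^{l-1}\big(1-(\mu+it)^2\big)^{1-\gamma}dt,\qquad\mu=\frac{u}{\sqrt{4+u^2}}.$$
As $\vartheta$ runs from $0$ to $\pi$, the parameter $\mu$ increases from $-1$ to $1$. The one-variable function $(1-z^2)^{1-\gamma}$ is $l$-admissible, since $\gamma-1>l$. By the case $m=1$ of the proposition, $\Phi^0$ has no zeros in $(0,\pi)$ and its argument increases by $l\pi$.

By (4.4), for small $\delta$ the function $\Psi$ has no zeros on the right side, and this side contributes $l\pi+o(1)$.

*The left side.* The reflection $x_2\mapsto-x_2$ reverses $\vartheta$ and replaces each wedge by its complement in $\{\xi_1>0\}$. Since $F_l(0)=0$, the complementary integral is $-\Phi$. Thus the left side, traversed downwards, also contributes $l\pi+o(1)$.

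The total change of argument is
$$2l\pi-2(l+1)\pi+o(1)=-2\pi+o(1).$$
So the winding number is $-1$ for small $\delta$. This is impossible, since all zeros have local degree $+1$.

### Step 2. Alternation of signs

We have $F_0>0$. For $m=1$ this is immediate. For $m\ge2$ it is the inequality $P_1>0$ on the hyperplane $\{x_1=\mu\}$.

Apply (4.2) at the points of $\overline K$ where $x_1$ is extremal. It shows that $F_0(b-\delta)$ and $F_0(a+\delta)$ are asymptotic to positive multiples of $\delta^{(m-1)/2-\beta}$.

Translate so that $0\in K$. Taylor's formula gives
$$\operatorname{Re}F_l(\mu)=\sum_{j=0}^{l-1}\operatorname{Re}F_{l-j}(0)\frac{\mu^j}{j!}+\int_0^\mu\frac{(\mu-s)^{l-1}}{(l-1)!}F_0(s)\,ds. \tag{4.5}$$
Since $\beta>l+(m-1)/2$, Fatou's lemma yields
$$\operatorname{Re}F_l(\mu)\to+\infty\quad(\mu\uparrow b),\qquad(-1)^l\operatorname{Re}F_l(\mu)\to+\infty\quad(\mu\downarrow a). \tag{4.6}$$
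In particular, $\operatorname{Re}F_1$ has a zero. Step 1 then implies $P_1\ne0$.

We claim that $P_1>0$, and that $P_l$ has zeros $a<\mu_1<\dots<\mu_{l-1}<b$ with
$$(-1)^{l-j}F_l(\mu_j)>0\qquad(1\le j\le l-1). \tag{4.7}$$
Fix a large $\varrho$, and consider the admissible functions
$$g_\tau=g\cdot(1-z^2/\varrho^2)^{-\tau},\qquad0\le\tau<\infty.$$
Their functions $F_j$ are jointly continuous in $(\tau,\mu)$. We show that the set of $\tau$ for which the claim holds is nonempty, open and closed.

*It is nonempty.* As $\tau\to\infty$,
$$g_\tau(\varrho z/\sqrt{2\tau})/g(0)\longrightarrow e^{z^2/2}.$$
For $z=x+i\xi$ with $x$ bounded, the left side is bounded in modulus by a constant times $(1+(|\xi|^2-|x|^2)/(2\tau))^{-\tau}$. This bound decreases in $\tau$ for large $\tau$. By dominated convergence, the rescaled functions $F_j$ converge locally uniformly, up to positive factors, to those of the one-variable Gaussian $e^{z^2/2}$.

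For that Gaussian, $P_1>0$, and $P_l$ is a positive multiple of the Hermite polynomial $He_{l-1}$, which has simple real zeros. Integration by parts gives $jF_{j+1}=\mu F_j-F_{j-1}$. Hence
$$j\operatorname{Im}(F_j\overline{F_{j+1}})=\operatorname{Im}(F_{j-1}\overline{F_j}),\qquad\operatorname{Im}(F_0\overline{F_1})=F_0P_1/2>0.$$
At a zero of $P_l$, positivity of $\operatorname{Im}(F_l'\overline{F_l})$ reads $-P_l'F_l>0$. This is (4.7). So the claim holds for large $\tau$.

*It is open.* The zeros are simple and the inequalities are strict.

*It is closed.* Since $P_1$ never vanishes, it is positive for all $\tau$. Let $\tau_\nu\to\tau$, with the claim true at each $\tau_\nu$. By (4.5) and Fatou's lemma, the limits (4.6) remain valid when $\tau_\nu\to\tau$ and $\mu$ simultaneously tends to an endpoint.

The signs in (4.7) at $\mu_1$ and $\mu_{l-1}$ are opposite to those in (4.6) at $a$ and $b$, respectively. So the zeros stay in a compact subset of $(a,b)$. Along a subsequence they converge to zeros of the limiting $P_l$ that satisfy (4.7) with weak inequalities. By Step 1 these inequalities are strict. In particular, the limiting zeros are distinct.

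The claim therefore holds at $\tau=0$. This proves part 1.

### Step 3. Monotonicity of the argument

Suppose that $\operatorname{Im}(F_l'\overline{F_l})$ vanishes somewhere. Then a nontrivial real combination
$$U=c_1\operatorname{Re}F_l+c_2\operatorname{Im}F_l$$
has a multiple zero. Part 1 excludes $c_1=0$, so we may take $c_1=1$.

By (4.6) and (4.7), $U$ changes sign at least $l$ times in $(a,b)$. Having a multiple zero, it has at least $l+1$ zeros counted with multiplicity. This contradicts Rolle's theorem, because $U^{(l)}=F_0>0$.

So $\operatorname{Im}(F_l'\overline{F_l})$ has constant sign. For $l=1$ it equals $F_0P_1/2>0$. For $l\ge2$ its value at $\mu_{l-1}$ is $-P_l'F_l/2>0$.

Finally, $F_l$ is real at exactly $l-1$ points. Its argument tends to a multiple of $\pi$ at each endpoint, by (4.6) and the boundedness of $P_l$ on $(a,b)$. The total increase is therefore $l\pi$. This proves Proposition 4.1. ∎

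## 5. Proofs of Theorems A and C

Put $m=n-1$. Choose linear coordinates $(t,x)\in\mathbb R\times\mathbb R^m$ with $e=(1,0)$, and normalize $G(e)=1$. Write
$$f(x)=p(1,x),\qquad K=\{x:(1,x)\in\Omega\},$$
and define $f_j,K_j$ from $p_j$ in the same way. For $\varepsilon>0$, put
$$I_\varepsilon=\int_{\mathbb R^m}G(1,i\xi)e^{-\varepsilon|\xi|^2}d\xi.$$

**Proposition 5.1.** *Let $k\ge0$ be an integer and let $\alpha>m+k-1$. Then $I_\varepsilon\ge0$. If $K$ is bounded and $v\in\mathbb R^m$, there are $\mu_1,\dots,\mu_k\in\{\langle v,x\rangle:x\in\overline K\}$ such that*
$$\int(\mu-i\langle v,\xi\rangle)^kG(1,i\xi)e^{-\varepsilon|\xi|^2}d\xi=I_\varepsilon\prod_{j=1}^k(\mu-\mu_j). \tag{5.1}$$

*Proof. Reduction to a smooth pair.* For $\eta>0$, the hyperbolic polynomial
$$p(t,(1+\eta)x)\,(t^2-\eta|x|^2)$$
has a cone whose section at $t=1$ has compact closure in $K$. By continuity of roots, so does every sufficiently close strictly hyperbolic approximation supplied by Nuij's theorem.

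As $\eta\downarrow0$ and the approximations improve, their restrictions to $t=1$ converge to $f$. By (2.1) and the Gaussian factor, the integrals in the proposition converge as well. Both conclusions pass to the limit. So we may assume that $p$ is strictly hyperbolic, that $K$ is bounded, and that $\overline K\subset K_j$ for all $j$.

Then $\partial_tp(1,x)\ne0$ on $\partial K$. Euler's identity gives $\langle x,\nabla f(x)\rangle=-\partial_tp(1,x)$ there, so $(f,K)$ is smooth. Since $\partial_tp>0$ on $\Omega$, we also have $\partial_tp(1,\cdot)>0$ on $\overline K$.

*Raising the order of the boundary singularity.* For $\eta>0$ and a large integer $N$, set
$$g(z)=G(1,z)\Big(1+\eta\,\frac{\partial_tp}{p}(1,z)\Big)\Big(1-\frac{\varepsilon z^2}{N}\Big)^{-N}.$$
We check that $g$ is $(m+k)$-admissible. We have $g=f^{-(\alpha+1)}h$, where
$$h=\big(f+\eta\,\partial_tp(1,\cdot)\big)\,(1-\varepsilon z^2/N)^{-N}\prod_jf_j^{-\beta_j}.$$
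Condition (a) holds because $\alpha+1>m+k$. Condition (b) holds for large $N$, by (2.1) and the decay of the second factor.

For (c), let $\hat x=(1,x)\in\Omega$ and $\hat\omega=(0,\omega)$. If $\operatorname{Im}\zeta>0$, all zeros of $s\mapsto p(\zeta\hat x+\hat\omega+se)$ lie in the open lower half-plane, by Gårding's theorem. Hence the real rational function
$$\varphi(\zeta)=\frac{\partial_tp}{p}(\zeta\hat x+\hat\omega)$$
maps the upper half-plane to the lower one. It vanishes at infinity, so $\varphi(\zeta)=\sum c_\nu/(\zeta+\kappa_\nu)$ with $c_\nu>0$ and $\kappa_\nu$ real. By homogeneity,
$$\frac{\partial_tp}{p}(1,x+z\omega)=z^{-1}\varphi(1/z)=\sum_\nu\frac{c_\nu}{1+\kappa_\nu z}.$$
The middle factor of $g$ therefore has the form $\psi$. The other factors form a positive multiple of a product $g_0$ with $\sum a_j\ge2N$. This proves (c).

Apply Proposition 4.1 and (4.1) with $l=k+1$, taking $\langle v,\cdot\rangle$ as first coordinate. The case $v=0$ of (5.1) is trivial. Now let $\eta\downarrow0$ and then $N\to\infty$. Dominated convergence applies because $(1+\varepsilon|\xi|^2/N)^{-N}$ decreases in $N$. ∎

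The next lemma passes from these integrals to the Riesz measure. It uses Dirichlet averages of the roots, as in [W].

**Lemma 5.2.** *Let $G$ be as in (1.1), with $\alpha>0$ and $D>m$. Suppose that $I_\varepsilon\ge0$ for every $\varepsilon>0$ and every choice of coordinates with $e=(1,0)$. Then $G$ is completely monotone.*

*Proof.* Fix one coordinate system and factor
$$G(t,x)=\prod_j(t+\lambda_j(x))^{-a_j},\qquad a_j>0,\quad\sum a_j=D.$$
Let $(W_j)$ have the Dirichlet distribution with parameters $(a_j)$. Put $Z_x=\sum W_j\lambda_j(x)$ and $\chi(\xi)=\mathbb E e^{-iZ_\xi}$. The function $\chi$ is bounded and continuous. So it is the Fourier transform, with kernel $e^{-i\langle w,\xi\rangle}$, of a tempered distribution $\sigma$.

Multiplying gamma integrals gives
$$G(t,i\xi)=\frac1{\Gamma(D)}\int_0^\infty e^{-st}s^{D-1}\chi(s\xi)\,ds\qquad(\operatorname{Re}t>0).$$
Let $Q$ be a homogeneous polynomial of degree $j<D-m$. Substituting this formula and rescaling $\xi$, we get
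$$\begin{aligned}I_{\varepsilon,Q}(w)&:=\int Q(i\xi)\,G(1-i\langle w,\xi\rangle,i\xi)\,e^{-\varepsilon|\xi|^2}d\xi\\&=\frac1{\Gamma(D)}\int_0^\infty e^{-s}s^{D-m-j-1}\int Q(i\xi)e^{i\langle w,\xi\rangle}\chi(\xi)e^{-\varepsilon|\xi|^2/s^2}d\xi\,ds.\end{aligned}$$
Pair with a test function in $w$ and use dominated convergence. As $\varepsilon\downarrow0$,
$$I_{\varepsilon,Q}\longrightarrow(2\pi)^m\frac{\Gamma(D-m-j)}{\Gamma(D)}\,Q(\partial)\sigma\quad\text{as distributions}. \tag{5.2}$$

Now $I_{\varepsilon,1}(w)$ is $I_\varepsilon$ computed in the coordinates $(t+\langle w,x\rangle,x)$. It is nonnegative by assumption, so $\sigma$ is a positive measure. Since $\chi$ is bounded and continuous with $\chi(0)=1$, it is a probability measure.

Comparing characteristic functions shows that, under $\sigma$, the variable $\langle w,x\rangle$ has the law of $Z_x$. For $(t,x)\in\Omega$ we have $t+Z_x>0$, and therefore
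$$G(t,x)=\mathbb E(t+Z_x)^{-D}=\frac1{\Gamma(D)}\int\!\!\int_0^\infty e^{-s(t+\langle w,x\rangle)}s^{D-1}\,ds\,\sigma(dw). \tag{5.3}$$
This is the required positive representation. ∎

**Proof of Theorem A.** If $n=2$, then $G$ is a product of nonpositive powers of linear forms that are positive on $\Omega$, and the gamma integral applies. The same is true if $d=1$. In that case every $\Omega_{p_j}$ equals the half-space $\Omega$, so every $p_j$ is a constant times a power of $p$.

Otherwise $m\ge2$ and $d\ge2$. For $\alpha>m-1$, we have $D\ge2\alpha>m$. Proposition 5.1 with $k=0$ and Lemma 5.2 give the result. The derivative inequalities defining complete monotonicity pass to the limit $\alpha=m-1=n-2$. ∎

**Proof of Theorem C.** Here $d\ge2$, $\alpha>m$, and $D\ge2\alpha>m+k$. Let
$$K_w=\{x:(1-\langle w,x\rangle,x)\in\Omega\}.$$
This set contains no line. By (2.1),
$$|G(1-i\langle w,\xi\rangle,i\xi)|\le C(1+|\xi|)^{-\alpha},$$
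locally uniformly in $w\in\mathbb R^m$. So (5.2) shows that $\sigma$ is a continuous function. By (5.3), the Riesz measure has density
$$R(s,sw)=s^{D-n}\sigma(w)/\Gamma(D)\qquad(s>0).$$

If $(1,w)\in\operatorname{int}\Omega^*$, then $K_w$ is bounded, locally uniformly in $w$. Every line through $0$ then has two roots at bounded distance. The product in (2.1) improves the bound above to $C(1+|\xi|)^{-2\alpha}$. Thus (5.2) holds locally uniformly there for $j\le k$, and $R$ is $C^k$ on $\operatorname{int}\Omega^*$.

Fix $y\in\operatorname{int}\Omega^*$. After scaling $y$, choose coordinates in which $e=(1,0)$ and $y=(1,0)$. The function $\partial_{(0,v)}^jR$ is homogeneous of degree $D-m-1-j$. Hence $k-j$ further derivatives in the direction $y$ multiply its value at $y$ by $\Gamma(D-m-j)/\Gamma(D-m-k)$.

Combining this with (5.2), and letting $\varepsilon\downarrow0$ in (5.1), gives
$$\partial_{(\mu,-v)}^kR(y)=\frac{\int(\mu-i\langle v,\xi\rangle)^kG(1,i\xi)\,d\xi}{(2\pi)^m\Gamma(D-m-k)}=\frac{\Gamma(D-m)}{\Gamma(D-m-k)}\,R(y)\prod_{j=1}^k(\mu-\mu_j). \tag{5.4}$$
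The $\mu_j$ are real and at most $\max_{\overline K}\langle v,\cdot\rangle$. The vector $(\mu,-v)$ lies in $\operatorname{int}\Omega^*$ exactly when $\mu$ exceeds this maximum.

The case $k=1$ of (5.4) shows that $R$ is nondecreasing in all directions of $\operatorname{int}\Omega^*$. It is positive at some interior point $y_0$. It is therefore positive on all the sets $sy_0+\operatorname{int}\Omega^*$ with $s>0$, and these sets cover $\operatorname{int}\Omega^*$. The hyperbolicity assertion now follows from (5.4).

Finally, let $\alpha>n$ and put $h=D-n>1$. By the case $k=2$, the quadratic
$$\partial_{\mu y+u}^2R(y)=h(h-1)R\,\mu^2+2(h-1)(\partial_uR)\,\mu+\partial_u^2R$$
has real zeros. Hence $hR\,\partial_u^2R\le(h-1)(\partial_uR)^2$, which says that $R^{1/h}$ is concave. ∎

## 6. Four variables: proof of Theorem B

If $d\le2$, then $p$ is a product of linear forms or a Lorentz form in at most four variables. These cases are covered by the gamma integral and the Lorentz result quoted in §1.

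Let $d\ge3$. By continuity we may assume $\alpha>1$, so that $D=d\alpha>3$. By Lemma 5.2 and the approximation in Proposition 5.1, it suffices to prove
$$I:=\int_{\mathbb R^3}g(i\xi)\,d\xi\ge0,\qquad g(z)=f(z)^{-\alpha}e^{\varepsilon z^2},$$
for a smooth real zero pair $(f,K)$ with $0\in K$.

We will write $I$ as an integral over a family of lines, each of which contributes a nonnegative amount. The use of one-dimensional concavity to fix the sign in a low-dimensional inversion formula is reminiscent of the analytic solution of the Busemann–Petty problem [GKS].

### Step 1. Good points on lines

For $x\in K$ and $\omega\in S^2$, factoring $f$ along the line gives
$$g(x+it\omega)=g(x)\int_{\mathbb R}e^{-ity}\rho(y)\,dy.$$
Here $\rho$ is the convolution of a Gaussian density with dilated, possibly reflected, gamma densities of shape $\alpha$. Since $\alpha>1$ and convolution preserves log-concavity, $\rho$ is smooth, positive and log-concave. Fourier inversion gives
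$$\int_{\mathbb R}g(x+it\omega)\,dt=2\pi g(x)\rho(0)>0, \tag{6.1}$$
$$\int_{\mathbb R}(it-s)^2g(x+it\omega)\,dt=2\pi g(x)\big(\rho''(0)-2s\rho'(0)+s^2\rho(0)\big). \tag{6.2}$$

Call $x+s\omega$ a *good point* of the line $\ell=x+\mathbb R\omega$ if (6.2) is nonpositive. By Cauchy's theorem, this does not depend on the choice of $x\in\ell\cap K$. It is also independent of the sign of $\omega$.

The good points form an interval. By log-concavity, this interval contains the point $c_0(\ell)$ at which (6.2) is minimal, given by $s=\rho'(0)/\rho(0)$. The point $c_0(\ell)$ depends smoothly on the line $\ell$ meeting $K$.

### Step 2. Nearly tangent lines

Let $r$ be the signed distance to $\partial K$, negative in $K$. It is convex. For some $\eta_0>0$ it is smooth on $\{r>-\eta_0\}$, with $|\nabla r|=1$. By Lemma 2.1 its level surfaces there have positive principal curvatures.

Put $r(\ell)=\min_\ell r$. If $r(\ell)>-\eta_0$, the minimum is attained at a unique point $c_1(\ell)$. It is nondegenerate, so $c_1(\ell)$ depends smoothly on $\ell$.

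*Claim: if $r(\ell)<0$ is sufficiently close to $0$, then $c_1(\ell)$ is good.*

Take lines $\ell_\nu$ with directions $\omega_\nu$, and suppose $r(\ell_\nu)=-\delta_\nu\uparrow0$. Put $x_\nu=c_1(\ell_\nu)$. Passing to a subsequence, assume that $(x_\nu,\omega_\nu)$ converges.

The direction $\omega_\nu$ is tangent to $\partial K$ at the point nearest to $x_\nu$. Hence $f(x_\nu)\asymp\delta_\nu$ and $\partial_{\omega_\nu}f(x_\nu)=O(\delta_\nu)$. By Lemma 2.1, we can factor
$$f(x_\nu+z\omega_\nu)=(a_\nu+b_\nu z-z^2)\tilde f_\nu(z),\qquad a_\nu\asymp\delta_\nu,\quad b_\nu=O(\delta_\nu),$$
where the $\tilde f_\nu$ are real-rooted and converge to a polynomial that is positive at $0$.

Uniformly in real $t$,
$$a_\nu+ib_\nu t+t^2=(a_\nu+t^2)\big(1+O(\sqrt{\delta_\nu})\big).$$
Consequently,
$$\int t^2g(x_\nu+it\omega_\nu)\,dt=\int\frac{t^2}{(a_\nu+t^2)^\alpha}\,k_\nu(t)\,dt, \tag{6.3}$$
where $|k_\nu(t)|\le Ce^{-\varepsilon t^2}$ and $k_\nu\to k$ uniformly. As in Step 1, $k$ is the Fourier transform of a positive Schwartz function $\tilde\rho$.

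The integral (6.3) is real. If $\alpha\ge3/2$, it tends to $+\infty$, because $k(0)>0$. If $1<\alpha<3/2$, it tends to
$$\int|t|^{2-2\alpha}k(t)\,dt=C_\alpha\int|y|^{2\alpha-3}\tilde\rho(y)\,dy>0.$$
In both cases, (6.2) with $s=0$ is eventually negative. This proves the claim.

Choose $0<\eta<\eta_0/2$ so that the claim holds whenever $-2\eta\le r(\ell)<0$. Using a smooth cutoff in $r(\ell)$, take a convex combination of $c_0$ and $c_1$. This defines a point $c(\ell)\in\ell$, depending smoothly on the unoriented line $\ell\subset\mathbb R^3$, such that:

* $c(\ell)$ is good whenever $\ell$ meets $K$;
* $c(\ell)=c_1(\ell)$ whenever $r(\ell)\ge-\eta$.

### Step 3. Choosing the family of lines

For $a\perp\omega$, define $S(\omega,a)$ by
$$c(a+\mathbb R\omega)=a+S(\omega,a)\,\omega.$$
The function $S$ is smooth, and $S(-\omega,a)=-S(\omega,a)$.

It is also bounded. The lines with $r(\ell)\le-\eta$ form a compact set. For every other line, $S=\langle x^*,\omega\rangle$, where $x^*\in\partial K$ is nearest to $c_1(\ell)$.

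We solve
$$\Delta H=-2S(\omega,\nabla H) \tag{6.4}$$
for an odd function $H$ on $S^2$. For odd $H\in C^1(S^2)$, the right side is odd, so it has mean zero. The map $H\mapsto\Delta^{-1}(-2S(\cdot,\nabla H))$ is continuous on the space of odd $C^1$ functions. Its image is bounded in $W^{2,4}$, hence precompact in $C^1$. Schauder's fixed point theorem gives a solution, which is smooth by elliptic regularity.

Write
$$s(\omega)=S(\omega,\nabla H),\qquad\ell_\omega=\nabla H+\mathbb R\omega,\qquad X(\omega)=c(\ell_\omega)=\nabla H+s\,\omega.$$
The component of $dX$ in $\omega^\perp$ is $B=\nabla^2H+s\,\mathrm{Id}$. It is symmetric, and it is traceless by (6.4). Hence
$$\operatorname{tr}B=0,\qquad\det B\le0. \tag{6.5}$$

Next we show that
$$\Delta X=(\Delta s+2s)\,\omega. \tag{6.6}$$
For a fixed vector $v$, let $\lambda(\omega)=\langle v,\omega\rangle$. Then $\nabla^2\lambda=-\lambda\,\mathrm{Id}$ and $\langle v,X\rangle=\langle\nabla\lambda,\nabla H\rangle+s\lambda$. Bochner's formula on the unit sphere and (6.4) give
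$$\Delta\langle\nabla\lambda,\nabla H\rangle=-2\lambda\Delta H+\langle\nabla\lambda,\nabla\Delta H\rangle=4s\lambda-2\langle\nabla\lambda,\nabla s\rangle.$$
Adding $\Delta(s\lambda)=\lambda\Delta s+2\langle\nabla\lambda,\nabla s\rangle-2s\lambda$ proves (6.6).

*Every line $\ell_\omega$ meets $K$.* Put $U(\omega)=r(\ell_\omega)$. On the open set $\{U>-\eta\}$, we have $U=r(X)$ and $\nabla r(X)\perp\omega$. For an orthonormal tangent frame $e_1,e_2$, convexity of $r$ and (6.6) give
$$\Delta U=\sum_{j=1}^2\nabla^2r\big(dX(e_j),dX(e_j)\big)+\langle\nabla r(X),\Delta X\rangle\ge0.$$
If $\max U\ge0$, the strong maximum principle would make $U$ constant on $S^2$. Then $\nabla r(X(\omega))$ would be a continuous unit tangent field on $S^2$, which is impossible. Thus $U<0$ everywhere.

### Step 4. Deforming the contour

Let $x(\omega)$ be the midpoint of the chord $\ell_\omega\cap K$. It is smooth, because the line crosses $\partial K$ transversally. Write $X=x+b\,\omega$, with $b$ a real function on $S^2$. The component of $dx$ in $\omega^\perp$ is then $B-b\,\mathrm{Id}$.

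Integrate the closed form $i^{-3}g\,dz_1\wedge dz_2\wedge dz_3$ over the maps
$$S^2\times\mathbb R\ni(\omega,t)\longmapsto\tau x(\omega)+it\omega,\qquad0\le\tau\le1.$$
Their real parts stay in a compact subset of $K$, and $g$ has Gaussian decay in $t$. By Stokes' theorem, the integral does not depend on $\tau$.

At $\tau=0$ it equals $\int_{S^2}\int_{\mathbb R}t^2g(it\omega)\,dt\,d\omega=2I$. At $\tau=1$, the Jacobian divided by $i^3$ is
$$-\det\big(B+(it-b)\mathrm{Id}\big)=-(it-b)^2-\det B.$$
Therefore
$$2I=\int_{S^2}\left[-\int_{\mathbb R}(it-b)^2g(x+it\omega)\,dt-\det B\int_{\mathbb R}g(x+it\omega)\,dt\right]d\omega.$$
The first term is nonnegative because $X(\omega)$ is a good point. The second is nonnegative by (6.1) and (6.5). Hence $I\ge0$, and $p^{-\alpha}$ is completely monotone for $\alpha\ge1$.

For $\alpha=1$, the Riesz measure $\mathcal R$ has Laplace transform $1/p$. Thus $p(\partial)\mathcal R=\delta_0$, so $\mathcal R$ is the fundamental solution supported in $\Omega^*$. ∎
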